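\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\sm}{\wedge}
\newcommand{\fa}{\mathfrak a}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Pic}{Pic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Twisted Spectra and Self-Maps of Minimal Period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ and every $n\ge 1$ we construct a finite spectrum of type $n$ with a self-map that induces multiplication by $v_n$ itself, rather than by a power of $v_n$. Its Brown--Peterson homology is free over $BP_*/(p,v_1,\dots,v_{n-1})$, so every Smith--Toda complex exists up to multiplicity. More generally, every invariant regular ideal is realized up to multiplicity, together with any finite set of elements of positive degree that are invariant modulo that ideal. We regard a spectrum with a self-map as a module over a Thom spectrum, and we build the module directly.
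\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}

The periodicity theorem of Hopkins and Smith~\cite{HS} provides every finite $p$-local spectrum of type $n$ with a self-map inducing some power of $v_n$. It does not say which power. The first examples had the smallest period possible. Write $I_n=(p,v_1,\dots,v_{n-1})$, and write $V(n-1)$ for a finite spectrum with Brown--Peterson homology $BP_*/I_n$. Adams~\cite{Ad} realized $v_1$ on $V(0)$ for $p\geq 3$, L.~Smith~\cite{Sm} realized $v_2$ on $V(1)$ for $p\ge5$, and Toda~\cite{To} realized $v_3$ on $V(2)$ for $p\ge7$. This pattern cannot continue indefinitely: Nave~\cite{Na} proved that $V((p+1)/2)$ does not exist for $p\ge 7$. At small primes the smallest complexes have longer periods, such as $v_1^4$, $v_2^9$ and $v_2^{32}$~\cite{Ad,BP,BHHM}.

A larger complex can have a shorter period. At the prime $2$, Davis and Mahowald~\cite{DM} found a four-cell complex with a $v_1^1$-self-map, and Bhattacharya and Egger~\cite{BE} found complexes with $v_2^1$-self-maps. These results depend on calculations at a particular height. The constructions that work at all heights~\cite{HS,Ra92} obtain the self-map from a vanishing line in an Adams spectral sequence, and they yield a sufficiently high power of $v_n$. This leaves the question of whether the period $v_n^1$ is attained by some finite complex for each $p$ and $n$. We know of no earlier example with $n\ge4$ at any prime.

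We answer this question at all primes and all heights. \emph{For every $p$ and every $n\ge 1$ there is a finite spectrum $W$ of type $n$, with $BP_*W$ free over $BP_*/I_n$, and a map $\Sigma^{2p^n-2}W\to W$ inducing multiplication by $v_n$ in $BP$-homology and in Morava $K$-theory} (Corollary~\ref{cor:vn}). The same holds for any invariant regular ideal $J$ and any element of positive degree that is invariant modulo $J$ (Theorem~\ref{thm:main}). These invariance conditions are necessary. So, once a multiplicity is allowed, there is no topological obstruction to realizing a regular ideal or its self-maps. The multiplicities we obtain are very large, and we prove nothing new about the existence of $V(n)$ itself.

The method has a parallel in Douglas's twisted parametrized stable homotopy theory~\cite{Do}. Douglas studies sections of bundles whose fibre is the category of spectra. He identifies these sections with modules over a Thom spectrum on the loop space of the base, and he extracts their invariants by passing to a ring, such as $MU$, over which the twist simplifies. (For a recent development see~\cite{HO}.) Over the circle, a section is a spectrum together with a periodicity operator. Here we reverse the usual order of construction. We first adjoin the periodicity as a free variable $t$, and then impose the equation $t=v_n$. The result is a module over the Thom spectrum $\Sph[t]$. It is a finite spectrum because $t$ has been eliminated, and it has a self-map because $t$ still acts.

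\subsection{Overview}

Section~\ref{sec:twisted} describes the Thom spectrum $\Sph[t]$ and the properties of its modules that we use. This ring is given an $\E_2$ structure only, so its modules have a tensor product but no symmetry.

Section~\ref{sec:algebra} is algebraic. We apply the Young symmetrizer used by J.~Smith~\cite{HS,Ra92} to a two-term complex, and show that the result is a sum of Koszul complexes. Thus a Koszul complex can be recovered, up to multiplicity, as a summand of a tensor power.

Section~\ref{sec:realization} carries this out for modules over an $\E_2$ ring. Any finitely generated invariant ideal is the image in complex bordism of a map from a finite even complex. We show that this complex can be chosen so that the tensor square of the cone admits a transposition. Transpositions are all that the symmetrizer requires, and no relations among them are needed. Section~\ref{sec:finite} applies the resulting realization theorem to $\Sph[t]$.

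Throughout, $p$ is an arbitrary prime and all spectra, including $\Sph$ and $MU$, are $p$-localized. Elements and ideals of graded rings are homogeneous. A regular sequence is required to generate a proper ideal.

\section{Self-Maps as Twisted Spectra}\label{sec:twisted}

We first recall the ring that governs spectra with a self-map. We then record the facts about modules and filtrations that replace commutativity in our argument.

\subsection{The Thom Spectrum of the Circle}

Consider the bundle of categories of spectra over $S^1$ with monodromy $\Sigma^d$. Its sections are spectra $W$ with an equivalence $\Sigma^dW\simeq W$. They are the modules over the Thom spectrum $\bigvee_{i\in\Z}S^{di}$ of the associated map $\Omega S^1\simeq\Z\to\Pic(\Sph)$~\cite[\S2.2.2, \S3.3.2]{Do}. For $d=2c>0$ this map is an $\E_2$ map, being the composite
\[
\Z\simeq\Omega^2BU(1)\longrightarrow\Omega^2BU\simeq\Z\times BU\xrightarrow{\ c\ }\Z\times BU\xrightarrow{\ J\ }\Pic(\Sph).
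\]
The Thom spectrum of an $\E_2$ map is an $\E_2$ ring~\cite{ABG}. Restricting to the non-negative integers, we obtain a connective $\E_2$ ring
\[
\Sph[t]=\bigvee_{i\ge0}S^{di},\qquad t\in\pi_d\Sph[t],\qquad MU_*\Sph[t]=MU_*[t];
\]
compare~\cite[\S3.4]{Rot}. A module over $\Sph[t]$ is a spectrum with a self-map of degree $d$, and inverting $t$ gives a section of the original bundle.

\begin{defn}
An $\E_2$ ring $R$ is \emph{admissible} if it is connective and $MU_*R$ is an integral domain concentrated in even degrees. An operation $\theta\in MU^*MU$ acts on $MU_*R$ through $\theta\sm\id_R$. A regular sequence $y_1,\dots,y_m$ in $MU_*R$ is \emph{invariant} if $\theta(y_i)\in(y_1,\dots,y_m)$ for all $\theta$ and all $i$.
\end{defn}

\begin{example}
The sphere is admissible. So is $\Sph[t_1]\sm\dots\sm\Sph[t_k]$, for variables of any positive even degrees. For $R=\Sph$, a regular sequence is invariant exactly when it generates an invariant ideal in the usual sense.
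\end{example}

\subsection{Modules over an $\E_2$ Ring}

The modules over an $\E_2$ ring $A$ form a stable monoidal $\infty$-category with unit $A$. The tensor product preserves colimits in each variable, and base change along a map of $\E_2$ rings is monoidal~\cite[\S4.8.5, \S7.1.2]{HA}. In particular the tensor product is bilinear over spectra: for spectra $Y,Y'$ and modules $X,X'$ there is a natural equivalence
\[
(Y\sm X)\otimes(Y'\sm X')\simeq (Y\sm Y')\sm(X\otimes X').
\]
When $A=MU\sm R$ it is likewise bilinear over $MU$-modules.

An element $z\in A_*$ is a map from a suspension of the unit to the unit. It therefore defines two natural maps $\Sigma^{|z|}X\to X$, namely $\rho_z=\id_X\otimes z$ and $\lambda_z=z\otimes\id_X$. By naturality both induce multiplication by $z$ on $\pi_*X$, but we may not assume that they are homotopic. We write $A/y$ for the cofibre of $y$.

\begin{lemma}\label{lem:quotient}
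Let $A$ be an $\E_2$ ring such that $A_*$ is an integral domain concentrated in even degrees. Let $y_1,\dots,y_m$ be a regular sequence generating the ideal $\fa$, and put $B=A/y_1\otimes\dots\otimes A/y_m$. Then the natural map $A\to B$ identifies $B_*$ with $A_*/\fa$, and $\rho_z$ is null on $B$ for every $z\in\fa$.
\end{lemma}

\begin{proof}
The module $X\otimes A/y$ is the cofibre of $\rho_y$ on $X$. The first claim follows by induction from regularity.

Each $y_i$ is nonzero in a domain, so $A/y_i$ has even homotopy. Hence a module map $\Sigma^{2j}A/y_i\to A/y_i$ is determined up to homotopy by its restriction to the bottom cell. It follows that $\rho_z\simeq\lambda_z$ on $A/y_i$ for every $z\in A_*$, and that $\rho_{y_i}$ is null on $A/y_i$.

On any tensor product, associativity gives $\rho_z\otimes\id\simeq\id\otimes\lambda_z$. We can therefore move $z$ across the factors of $B$ one at a time, and $\rho_z$ on $B$ is homotopic to the map given by $\rho_z$ on the $i$th factor. Taking $z=y_i$ shows that $\rho_{y_i}$ is null on $B$. The elements $z$ for which $\rho_z$ is null on $B$ form an ideal, which proves the second claim.
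\end{proof}

\subsection{Filtered Modules}

A \emph{filtered module} is a sequence $F_0X\to F_1X\to\cdots$ of modules, and we set $F_qX=0$ for $q<0$. All our filtrations are eventually constant, and we call the final value the underlying module. The cofibre $\gr_qX$ of $F_{q-1}X\to F_qX$ is the part of \emph{weight} $q$. There is a spectral sequence with $E^1=\pi_*\gr X$, whose differential $d^1$ is induced by the connecting map $\partial\colon\gr X\to\Sigma\gr X$. Since the filtrations are finite, a filtered map that is an isomorphism on $E^2$ is an equivalence of underlying modules.

Filtered modules are tensored by Day convolution. One has $\gr(X\otimes X')\simeq\gr X\otimes\gr X'$, with connecting map $\partial\otimes\id+\id\otimes\partial$. An unfiltered module is regarded as having weight zero. A module written as a sum of pieces of given weights is given the split filtration.

\section{Symmetrizers and Koszul Complexes}\label{sec:algebra}

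This section contains the algebraic model for our construction. The idempotent is a variant of the one in~\cite[Appendix C]{Ra92}, and we prove the properties that we need.

\subsection{The Idempotent}

Fix $r\ge1$. Let $V$ be the free $\Z_{(p)}$-module on one even generator $w_0$ and $r$ odd generators $w_1,\dots,w_r$. Consider the Young diagram with $p-1$ rows of length $i$ for each $i=1,\dots,r$. It has $r$ columns and $\ell=(p-1)r(r+1)/2$ boxes, which we use to index the factors of $V^{\otimes\ell}$. The group $\Sigma_\ell$ acts on $V^{\otimes\ell}$ with Koszul signs.

Let $a$ be the sum of the permutations preserving each row, and let $b$ be the signed sum of those preserving each column. Young's theorem states that $(ba)^2=h\cdot ba$, where $h$ is the product of the hook lengths~\cite[Lecture 4]{FH}. Take a row of length $i$ that is the $s$th from the bottom among the rows of that length, so that $1\le s\le p-1$. Its box in column $j$ has hook length
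\[
(i-j)+\bigl((s-1)+(p-1)(i-j)\bigr)+1=s+p(i-j).
\]
Thus $h$ is prime to $p$, and $e=ba/h$ is an idempotent in $\Z_{(p)}[\Sigma_\ell]$. Put $L=eV^{\otimes\ell}$.

\begin{lemma}\label{lem:young}
The module $L$ is nonzero. If $U\subset V$ is spanned by $r-1$ of the odd generators, then $eU^{\otimes\ell}=0$.
\end{lemma}

\begin{proof}
Let $z$ be the monomial with $w_j$ in every box of column $j$. A column permutation acts on $z$ by its sign. A nontrivial row permutation carries $z$ to a different monomial, up to sign, and no column permutation carries that monomial back to $\pm z$. So the coefficient of $z$ in $baz$ is the order of the column group, which is nonzero in $\Z_{(p)}$.

A monomial $z'$ in $U^{\otimes\ell}$ has a repeated odd letter in the first row, which has length $r$. The corresponding transposition acts on $z'$ by $-1$. Hence $az'=-az'$, and $az'=0$ because $U^{\otimes\ell}$ is torsion-free.
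\end{proof}

\subsection{The Koszul Summand}

For $1\le i\le r$ let $\partial_i$ be the odd endomorphism of $V$ that sends $w_i$ to $w_0$ and kills the other generators. Extend it to $V^{\otimes\ell}$ as a graded derivation. The $\partial_i$ commute with $\Sigma_\ell$. They anticommute and have square zero, because all products $\partial_i\partial_j$ vanish on $V$ and odd operators on different tensor factors anticommute. So $L$ is a module over the exterior algebra $\Lambda_m=\Lambda_{\Z_{(p)}}(\partial_1,\dots,\partial_m)$ for each $m\le r$. We give $V^{\otimes\ell}$ and $L$ the multigrading that counts the occurrences of each letter.

\begin{prop}\label{prop:free}
For each $m\le r$, the module $L$ is free over $\Lambda_m$ on a homogeneous basis.
\end{prop}

\begin{proof}
We first show that $(L,\partial_i)$ is exact. As a complex, $(V,\partial_i)$ is the sum of the contractible complex spanned by $w_i$ and $w_0$ and the span $U$ of the other $r-1$ odd generators. Therefore $V^{\otimes\ell}$ is the sum of $U^{\otimes\ell}$ and a contractible complex, and both summands are stable under $\Sigma_\ell$. By Lemma~\ref{lem:young}, $L$ is a retract of the contractible summand.

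We now use induction on $m$. The rings $\Lambda_m$ are local, so their finitely generated graded projective modules have homogeneous bases. This settles $m=0$. Suppose $L$ is free over $\Lambda_{m-1}$. Decompose $L=\bigoplus_cL(c)$ according to the number $c$ of occurrences of $w_m$. Each $L(c)$ is a $\Lambda_{m-1}$-summand of $L$, hence projective. The maps $\partial_m\colon L(c)\to L(c-1)$ are $\Lambda_{m-1}$-linear in the graded sense, and they form a bounded exact complex of projectives. Such a complex splits. So $L=L'\oplus\partial_mL'$ for a graded projective $\Lambda_{m-1}$-submodule $L'$ on which $\partial_m$ is injective. A $\Lambda_{m-1}$-basis of $L'$ is then a $\Lambda_m$-basis of $L$.
\end{proof}

\begin{cor}\label{cor:koszul}
Let $A_*$ be a commutative $\Z_{(p)}$-algebra concentrated in even degrees. Let $y_1,\dots,y_m$ be a regular sequence generating $\fa$, with $m\le r$. Let $C=A_*\otimes V$ have differential $\sum_{i\le m}y_i\partial_i$, and form $C^{\otimes\ell}$ over $A_*$. Then there are a nonzero, finitely generated, free, multigraded $\Z_{(p)}$-module $L_1$ and a homogeneous map $\pi\colon V^{\otimes\ell}\to L_1$ such that
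\[
eC^{\otimes\ell}\subset A_*\otimes V^{\otimes\ell}\longrightarrow (A_*/\fa)\otimes L_1
\]
is a quasi-isomorphism, where the target has zero differential.
\end{cor}

\begin{proof}
Write $L=\Lambda_m\otimes L_0$, with $L_0\neq 0$ by Lemma~\ref{lem:young}. The complex $eC^{\otimes\ell}=A_*\otimes L$ is a sum of copies of $A_*\otimes\Lambda_m$, with differential given by left multiplication by $\sum y_i\partial_i$. This is the Koszul complex of a regular sequence, so its homology is a copy of $A_*/\fa$ generated by $\partial_1\cdots\partial_m$. Put $L_1=\partial_1\cdots\partial_mL_0$. Let $\pi$ be $e$ followed by the projection of $\Lambda_m\otimes L_0$ onto its top exterior degree.
\end{proof}

\section{Realization of Invariant Ideals}\label{sec:realization}

We now lift Corollary~\ref{cor:koszul} to modules over an admissible ring. There are three steps: we realize the complex $C$, we lift the idempotent $e$, and we compute the resulting summand after base change to $MU$.

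\begin{theorem}\label{thm:realize}
Let $R$ be an admissible $\E_2$ ring and put $A=MU\sm R$. Let $y_1,\dots,y_m$ be an invariant regular sequence in $A_*$, and put $B=A/y_1\otimes\dots\otimes A/y_m$. Then there is a compact $R$-module $W$ such that the $A$-module $MU\sm W$ is equivalent to a finite, nonempty sum of suspensions of $B$.
\end{theorem}

For $m=0$ we may take $W=R$, so assume $m\ge1$. We keep this notation, and write $\fa=(y_1,\dots,y_m)$, for the rest of the section.

\subsection{The Cone on an Invariant Ideal}

\begin{lemma}\label{lem:cone}
There are a finite spectrum $N$ with even cells and a map of $R$-modules $u\colon N\sm R\to R$ with the following properties.
\begin{enumerate}
\item Every map of spectra $\Sigma N\sm N\to R$ is null.
\item The $A_*$-module $A_*N$ has a homogeneous basis $n_1,\dots,n_r$, with $r\ge m$, such that $u_*n_i=y_i$ for $i\le m$ and $u_*n_i=0$ for $i>m$.
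\end{enumerate}
\end{lemma}

\begin{proof}
Give $MU$ a cell structure of finite type, with even cells and a single $0$-cell. Let $D$ be the largest of the degrees $|y_i|$, and let $\iota\colon P\to MU$ be the inclusion of the $(2D+2)$-skeleton. Since $R$ is connective, the maps
\[
P\sm R\to MU\sm R,\qquad P\sm P\sm R\to MU\sm MU\sm R
\]
are isomorphisms on $\pi_j$ for $j\le 2D+2$. Lift $y_i$ to $\pi_{|y_i|}(P\sm R)$ and dualize the lift to a map $u_i\colon\Sigma^{|y_i|}P^\vee\to R$, where $P^\vee$ is the Spanier--Whitehead dual. Put $N=\bigvee_i\Sigma^{|y_i|}P^\vee$, and let $u$ be the module map determined by the $u_i$.

For (1), we have
\[
[\Sigma N\sm N,R]=\bigoplus_{i,j}\pi_{|y_i|+|y_j|+1}(P\sm P\sm R)=\bigoplus_{i,j}\pi_{|y_i|+|y_j|+1}(MU\sm MU\sm R).
\]
This vanishes because $MU\sm MU$ is a sum of even suspensions of $MU$ and $MU_*R$ is even.

For (2), note that $MU_*(P^\vee)=MU^{-*}(P)$ is a free $MU_*$-module. The class $\iota$ is part of a basis, since it restricts to a generator on the bottom cell. Every class in $MU^*(P)$ is the restriction of an operation $\theta\in MU^*MU$, and $u_i$ carries that class to $\theta(y_i)$. By invariance, the image of $u_*\colon A_*N\to A_*$ lies in $\fa$. For $i\le m$ let $n_i$ be the class $\iota$ in the $i$th summand, so that $u_*n_i=y_i$. Complete these classes to a basis. Each further basis element $n$ has $u_*n=\sum c_iy_i$ for some $c_i\in A_*$, and we replace it by $n-\sum c_in_i$.
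\end{proof}

Let $Q$ be the cofibre of $u$, filtered by $F_0Q=R$ and $F_1Q=Q$. Then $\gr Q=G\sm R$, where $G=\Sph\vee\Sigma N$ has $\Sph$ in weight $0$ and $\Sigma N$ in weight $1$. By Lemma~\ref{lem:cone}(2), the $E^1$ complex of $MU\sm Q$ is the complex $C$ of Corollary~\ref{cor:koszul}. Here $w_0$ is the class of $\Sph$ and $w_i$ is, up to sign, the suspension of $n_i$. We take $\ell$ and $e$ as in Section~\ref{sec:algebra} for this value of $r$.

\subsection{Transpositions}

The tensor product of $R$-modules provides no map exchanging the factors of $Q\otimes Q$. We construct one by hand. This is the purpose of condition (1) in Lemma~\ref{lem:cone}.

\begin{lemma}\label{lem:swap}
There is a filtered $R$-module map $s\colon Q\otimes Q\to Q\otimes Q$ whose associated graded is homotopic to $\sigma\sm\id_R$, where $\sigma$ is the symmetry of $G\sm G$.
\end{lemma}

\begin{proof}
Write $F_q$ and $\gr_q$ for the stages and quotients of $Q\otimes Q$. Then $F_0=R$, the stage $F_1$ is the pushout $Q\sqcup_RQ$, and $\gr_2=\Sigma N\sm\Sigma N\sm R$. Exchanging the two halves of the pushout gives a map $s_1\colon F_1\to F_1$ that is the identity on $F_0$ and induces $\sigma$ on $\gr_1$.

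The stage $F_2$ is the cofibre of an attaching map $\alpha\colon\Sigma^{-1}\gr_2\to F_1$. The composite of $\alpha$ with $F_1\to\gr_1$ is the connecting map $\partial\otimes\id+\id\otimes\partial$. By bilinearity of the tensor product over spectra, $\partial\otimes\id$ and $\id\otimes\partial$ are conjugate under $\sigma$. So their sum commutes with $\sigma$. It follows that $s_1\alpha-\alpha\sigma$ becomes null in $\gr_1$, and hence lifts to a module map
\[
\Sigma^{-1}\gr_2\simeq(\Sigma N\sm N)\sm R\longrightarrow F_0=R.
\]
This map is null by Lemma~\ref{lem:cone}(1). A homotopy $s_1\alpha\simeq\alpha\sigma$ extends $s_1$ over $F_2$, and the extension induces $\sigma$ on $\gr_2$.
\end{proof}

We do not claim that $s$ is an involution or that it satisfies the braid relation. Those relations hold on the associated graded, and this is enough.

\begin{prop}\label{prop:summand}
There are a filtered $R$-module $W$ and a filtered map $W\to Q^{\otimes\ell}$ whose associated graded is the inclusion of the summand $(eG^{\sm\ell})\sm R$ of $G^{\sm\ell}\sm R$. The underlying module of $W$ is compact.
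\end{prop}

\begin{proof}
Applying $s$ to adjacent factors gives filtered self-maps $s_1,\dots,s_{\ell-1}$ of $Q^{\otimes\ell}$. On the associated graded $G^{\sm\ell}\sm R$ they induce the adjacent transpositions of the factors of $G^{\sm\ell}$. Write $e$ as a $\Z_{(p)}$-linear combination of words in adjacent transpositions, and let $\tilde e$ be the same combination of words in the $s_j$. Then $\gr\tilde e\simeq e\sm\id_R$.

Define $W$ to be the homotopy limit, in filtered modules, of the tower
\[
\cdots\xrightarrow{\ \tilde e\ }Q^{\otimes\ell}\xrightarrow{\ \tilde e\ }Q^{\otimes\ell},
\]
with its projection to the last term. The functor $\gr_q$ commutes with limits. The idempotent $e$ splits the spectrum $G^{\sm\ell}$ in each weight, so on $\gr_q$ the tower is the sum of a constant tower and a tower of null maps. The limit is the constant summand, as claimed. Finally, $W$ has a finite filtration whose quotients are retracts of compact modules.
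\end{proof}

\subsection{Base Change to Complex Bordism}

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
Take $W$ as in Proposition~\ref{prop:summand}. Put $Q_A=MU\sm Q$ and $X=MU\sm Q^{\otimes\ell}$. Base change is monoidal, so $X$ is the $\ell$-fold tensor power of $Q_A$ over $A$. Its $E^1$ complex is $C^{\otimes\ell}$, on which $\Sigma_\ell$ acts by signed permutations. By Proposition~\ref{prop:summand}, the map $MU\sm W\to X$ identifies the $E^1$ complex of $MU\sm W$ with the subcomplex $eC^{\otimes\ell}$.

The module $B\otimes Q_A$ is the cofibre of $\id_B\otimes u$. In the basis $n_1,\dots,n_r$, each component of this map is either zero or one of the maps $\rho_{y_i}$. By Lemma~\ref{lem:quotient} it is null. So there is a filtered equivalence $B\otimes Q_A\simeq G\sm B$ that is the identity on the associated graded. Applying this $\ell$ times, we obtain
\[
B\otimes X\simeq G^{\sm\ell}\sm B=B\otimes(G^{\sm\ell}\sm A),
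\]
where the right side has the split filtration. The map $A\to B$ therefore gives a filtered map
\[
X\longrightarrow B\otimes(G^{\sm\ell}\sm A).
\]
On $E^1$ it is the reduction $A_*\otimes V^{\otimes\ell}\to(A_*/\fa)\otimes V^{\otimes\ell}$.

Let $\pi\colon V^{\otimes\ell}\to L_1$ be as in Corollary~\ref{cor:koszul}. The multigrading determines both topological degree and weight. Let $Z$ be the free $A$-module on a homogeneous basis of $L_1$, with those degrees and weights. Since $G^{\sm\ell}\sm A$ is a free $A$-module, $\pi$ is realized by a weight-preserving map $G^{\sm\ell}\sm A\to Z$. Now consider the filtered composite
\[
MU\sm W\longrightarrow X\longrightarrow B\otimes(G^{\sm\ell}\sm A)\longrightarrow B\otimes Z.
\]
On $E^1$ it is the quasi-isomorphism of Corollary~\ref{cor:koszul}. It is thus an isomorphism on $E^2$, and so an equivalence of underlying $A$-modules. The target is a finite, nonempty sum of suspensions of $B$.
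\end{proof}

\section{Finite Complexes of Minimal Period}\label{sec:finite}

We apply Theorem~\ref{thm:realize} to the Thom spectra of Section~\ref{sec:twisted}. We first treat a general regular ideal, and then the ideals $I_n$.

\subsection{Realization of Self-Maps}

Let $J\subset MU_*$ be an invariant ideal. An element $x$ is \emph{invariant modulo} $J$ if $\eta_R(x)\equiv\eta_L(x)$ modulo $J\cdot MU_*MU$. Equivalently, $\theta(x)\equiv\theta(1)x$ modulo $J$ for every $\theta\in MU^*MU$.

\begin{theorem}\label{thm:main}
Let $J\subset MU_*$ be generated by a finite regular sequence, and let $x_1,\dots,x_k\in MU_*$, with $k\ge0$, have positive even degrees. The following are equivalent.
\begin{enumerate}
\item The ideal $J$ is invariant and each $x_j$ is invariant modulo $J$.
\item There is a finite spectrum $W$ such that $MU_*W$ is a nonzero free $MU_*/J$-module, together with maps $f_j\colon\Sigma^{|x_j|}W\to W$ inducing multiplication by $x_j$ on $MU_*W$.
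\end{enumerate}
When these hold, the $f_j$ can be chosen to commute up to homotopy, and so that $MU\sm f_j$ is homotopic to multiplication by $x_j$ as a map of $MU$-modules.
\end{theorem}

\begin{proof}
Assume (1), and let $z_1,\dots,z_n$ be a regular sequence generating $J$. Take $R=\Sph[t_1]\sm\dots\sm\Sph[t_k]$ with $|t_j|=|x_j|$, so that $A_*=MU_*[t_1,\dots,t_k]$. The sequence
\[
z_1,\ \dots,\ z_n,\ t_1-x_1,\ \dots,\ t_k-x_k
\]
is regular, because $t_j-x_j$ is monic in $t_j$. The ideal $\fa$ that it generates has $A_*/\fa=MU_*/J$. Since $t_j$ comes from $\pi_*R$, we have $\theta(t_j)=\theta(1)t_j$, and so
\[
\theta(t_j-x_j)=\theta(1)(t_j-x_j)-\bigl(\theta(x_j)-\theta(1)x_j\bigr)\in\fa .
\]
Also $\theta(z_i)\in J$. The sequence is therefore invariant. Theorem~\ref{thm:realize} gives a compact $R$-module $W$ such that $MU\sm W$ is a finite, nonempty sum of suspensions of $B$. By Lemma~\ref{lem:quotient}, $MU_*W$ is free of finite nonzero rank over $MU_*/J$.

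We claim that $W$ is a finite spectrum. It is bounded below, being a compact module over a connective ring. There is a K\"unneth spectral sequence~\cite[IV.4.1]{EKMM}
\[
\operatorname{Tor}^{MU_*}(\Z_{(p)},MU_*W)\Longrightarrow H_*(W;\Z_{(p)}).
\]
The Koszul resolution of $MU_*/J$ shows that the left side is a finitely generated $\Z_{(p)}$-module. A bounded below $p$-local spectrum with finitely generated total homology is finite.

Let $f_j$ be the map $\rho_{t_j}$ on the $R$-module $W$. These maps commute up to homotopy because $\pi_*R$ is commutative. Base change is monoidal, so $MU\sm f_j$ is $\rho_{t_j}$ on the $A$-module $MU\sm W$. By Lemma~\ref{lem:quotient}, $\rho_{t_j}-\rho_{x_j}$ is null on $B$, and hence on $MU\sm W$. Finally, $\rho_{x_j}$ is scalar multiplication by $x_j$, because the tensor product of $A$-modules is bilinear over $MU$. This proves (2) and the last sentence of the theorem.

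Conversely, assume (2), and let $w$ be a basis element of $MU_*W$ of lowest degree. For degree reasons its coaction is $\psi(w)=1\otimes w$. An element $\gamma\otimes w$ of $MU_*MU\otimes_{MU_*}MU_*W$ vanishes exactly when $\gamma\in MU_*MU\cdot\eta_R(J)$. For $z\in J$ we have $0=\psi(zw)=\eta_L(z)\otimes w$. Together with its conjugate, this shows that $J$ is invariant. Since $f_j$ induces a map of comodules, $\eta_L(x_j)\otimes w=\eta_R(x_j)\otimes w$. So $x_j$ is invariant modulo $J$.
\end{proof}

\begin{remark}\label{rem:BP}
The implication from (1) to (2) also holds for $BP$. There are maps of ring spectra $BP\to MU\to BP$ with composite the identity, and $MU_*$ is polynomial over $BP_*$. An invariant regular ideal of $BP_*$ therefore extends to one of $MU_*$, and invariant elements remain invariant. The conclusion follows from the natural isomorphism $BP_*W\cong BP_*\otimes_{MU_*}MU_*W$.
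\end{remark}

\subsection{The Period $v_n$}

Let $v_i\in MU_{2p^i-2}$ be the coefficient of $x^{p^i}$ in the $p$-series, so that $v_0=p$. The sequence $v_0,v_1,\dots$ is regular, the ideal $I_n=(v_0,\dots,v_{n-1})$ is invariant, and $v_n$ is invariant modulo $I_n$~\cite{La}. We use the same names for the images in $BP_*$.

\begin{cor}\label{cor:vn}
For every prime $p$ and every $n\ge1$ there are a finite spectrum $W$ of type $n$ and a map $f\colon\Sigma^{2p^n-2}W\to W$ with the following properties.
\begin{enumerate}
\item $BP_*W$ is a nonzero free $BP_*/I_n$-module, and $BP_*f$ is multiplication by $v_n$.
\item $K(n)_*f$ is multiplication by $v_n$, and $K(i)_*f=0$ for $i\ne n$.
\item The cofibre of $f$ has $BP$-homology that is nonzero and free over $BP_*/I_{n+1}$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} with $J=I_n$ and $x_1=v_n$. Statement (1) follows by base change to $BP_*$. Statement (3) follows from (1), since $v_n$ is not a zero divisor modulo $I_n$.

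We have $v_{n-1}^{-1}BP_*W=0$ and $v_n^{-1}BP_*W\neq0$. The spectrum $v_i^{-1}BP$ has the same acyclics as $K(0)\vee\dots\vee K(i)$~\cite[Theorem 2.1]{Ra84}, so $W$ has type $n$. Each $K(i)$ is an $MU$-module, and $K(i)\sm f$ is obtained from $MU\sm f$ by applying $K(i)\sm_{MU}(-)$. By the last sentence of Theorem~\ref{thm:main}, it is scalar multiplication by $v_n$. For $i>n$ the image of $v_n$ in the ring $K(i)_*$ is zero, and for $i<n$ the group $K(i)_*W$ is zero. This proves (2).
\end{proof}

The telescope $f^{-1}W$ is a twisted spectrum over the circle with monodromy $\Sigma^{2p^n-2}$. Over $MU$, its periodicity operator is $v_n$.

\begin{remark}
The spectrum $W$ is cut out of a tensor power of exponent $(p-1)r(r+1)/2$, where $r$ is the number of cells of $N$. We have made no attempt to make it small. Its $BP$-homology has generators of both parities, which come from the basis elements $n_i$ with $i>m$. By Nave's theorem, the multiplicity in Corollary~\ref{cor:vn} cannot always be reduced to one.
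\end{remark}

\subsection*{Acknowledgments}

Several ideas here are borrowed. The description of periodic spectra as twisted spectra over the circle, and of twisted spectra as modules over Thom spectra, is taken from Douglas~\cite{Do}. The $\E_2$ structure on $\Sph[t]$ is the one used by Lurie~\cite{Rot}. Cutting finite complexes out of smash powers with a Young symmetrizer is due to J.~Smith~\cite{HS,Ra92}, following Mitchell's use of the Steinberg idempotent~\cite{Mi}; the exactness argument in Proposition~\ref{prop:free} is adapted from Smith's. Lemma~\ref{lem:quotient} is an $\E_2$ version of an argument in~\cite[Chapter V]{EKMM}. What we add is the application of the symmetrizer to the cone on an invariant ideal, and the transposition that allows this to be done over $\Sph[t]$.

\end{document}
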